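# A Chvátal–Erdős theorem for digraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every digraph with independence number at most $a$ and strong connectivity at least $Ca^5\log^3(2a)$ has a Hamilton cycle. Whether any function of $a$ suffices was an open question, discussed by Jackson and Ordaz in 1990 and posed again by Kühn and Osthus. For fixed $a$, we also show that connectivity $O(k)$ makes such a digraph $k$-linked, and that connectivity $O(k^2)$ gives $k$ arc-disjoint Hamilton cycles. Finally, arc-connectivity polynomial in $a$ forces a spanning closed trail.

## 1. Introduction

Chvátal and Erdős [5] proved that a graph on at least three vertices is Hamiltonian if its connectivity is at least its independence number. For a digraph $D$, let $\alpha(D)$, also written $\alpha_0(D)$, be the largest size of a vertex set spanning no arc. Call $D$ *$\kappa$-strong* if it has more than $\kappa$ vertices and stays strongly connected after deleting any set of fewer than $\kappa$ vertices.

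**Question** (Jackson and Ordaz [7]; Kühn and Osthus [9, §2.4]). Is there a function $f_0$ such that every $f_0(a)$-strong digraph with $\alpha(D)\le a$ has a Hamilton cycle?

### Previous results

Camion's theorem gives $f_0(1)=1$. The question is still listed as open in 2026 [11], and to my knowledge it was open for every $a\ge2$. Weaker conclusions were known: a strong digraph with $\alpha\le2$ has a Hamilton path (Chen and Manalastas [4]), and a strong digraph can be covered by $\alpha$ cycles that may overlap (Bessy and Thomassé [3]).

Hamiltonicity was known in terms of the larger parameter $\alpha_2$, the largest size of a set spanning no 2-cycle. When $\alpha_2\le a$, Jackson [6] showed that connectivity $2^a(a+2)!$ suffices. Ai and Shi [1] improved this to $12000a^2$, and Li and Ning [10] to $O(a\log^4a/(\log\log a)^2)$. These theorems say nothing about oriented graphs, where $\alpha_2$ is the number of vertices.

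### New results

Below, $C$ is an absolute constant and $a,k$ are positive integers.

**Theorem 1.** Every $Ca^5\log^3(2a)$-strong digraph with $\alpha\le a$ has a Hamilton cycle.

This answers the question with a polynomial bound. I do not claim that the exponent is optimal; the symmetric digraph of $K_{a-1,a}$ gives only $f_0(a)\ge a$. Theorem 1 is the case $k=1$ of the next result.

**Theorem 2.** Every $Ca^5\log^3(2a)\,k^2$-strong digraph with $\alpha\le a$ has $k$ arc-disjoint Hamilton cycles.

For tournaments, Kühn, Lapinskas, Osthus and Patel [8] proved this with connectivity $O(k^2\log^2k)$, and Pokrovskiy [13] with $O(k^2)$. The order $k^2$ is necessary already for tournaments [8].

A digraph is *$k$-linked* if, for all distinct $x_1,\dots,x_k,y_1,\dots,y_k$, it has vertex-disjoint paths from $x_i$ to $y_i$ for $1\le i\le k$. Thomassen [14] showed that no amount of connectivity makes a general digraph 2-linked. Pokrovskiy [12] proved that $452k$-strong tournaments are $k$-linked. We obtain a linear bound for every fixed independence number.

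**Theorem 3.** Every $Ca^2\log^2(2a)\,k$-strong digraph with $\alpha\le a$ is $k$-linked.

Bang-Jensen and Thomassé conjectured that arc-connectivity at least $\alpha$ forces a spanning closed trail (see [2]). Liu and Zhou [11] note that it is open whether any constant arc-connectivity suffices when $\alpha=2$. We prove the conjecture with a polynomial in place of $\alpha$.

**Theorem 4.** Every digraph with $\alpha\le a$ and arc-connectivity at least $Ca^6\log^2(2a)$ has a spanning closed trail.

### Method

We use the method of linkage structures, introduced in [8], in the form developed by Pokrovskiy [13]. One builds flexible structures around almost dominating sets, covers the other vertices by a few paths, and joins these paths through the structures. Two further ideas come from these papers. Undominated vertices can be made to have large degree compared with their number [8, 13], and such a vertex can be handled by pulling one of its neighbours out of a path [13].

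Three new ingredients take the method beyond tournaments.

- A rank function with $O(a)$ values organises the undominated vertices, whose degrees may lie at many different scales (§3).
- Short antidirected paths replace transitive subtournaments (§4 and §6).
- Short *undirected* routes can be turned into a directed linkage once their backward arcs lie on disjoint directed cycles (§5).

## 2. Conventions and standard tools

Digraphs are finite, with no loops or parallel arcs; 2-cycles are allowed. Paths and cycles are directed unless stated otherwise. A *neighbour* is an in-neighbour or an out-neighbour. Logarithms are natural.

Throughout, $D$ has vertex set $V$ and satisfies $\alpha(D)\le a$. We write $\delta$ for the minimum of all its in-degrees and out-degrees, so $\delta\ge\kappa$ if $D$ is $\kappa$-strong. Every statement has a mirror image, obtained by reversing all arcs. Put
$$h=800a,\qquad p=20h,\qquad \theta=ap,\qquad g=\lceil 4a+8a\log\theta\rceil .$$
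Then $g=O(a\log 2a)$, $g\ge80a$, $h\le10g$ and $8a\log a\le g/2$.

We use the following standard facts.

- **Turán.** An $m$-vertex digraph with independence number at most $\beta$ has average in-degree, and average out-degree, at least $(m/\beta-1)/2$.
- **Menger.** In a $\kappa$-strong digraph, for any disjoint sets $X,Y$ of size $m\le\kappa$, there are $m$ disjoint paths from $X$ to $Y$.
- **Hall.** A bipartite graph with parts of size $m$ and minimum degree at least $m/2$ has a perfect matching.
- **Local Lemma.** Suppose each of finitely many events has probability at most $\pi$ and is mutually independent of all but at most $d$ others. If $e\pi(d+1)\le1$, then with positive probability none occurs.

Each vertex $v$ has two *signed copies* $v^+$ and $v^-$, with $\deg(v^+)=d_D^+(v)$ and $\deg(v^-)=d_D^-(v)$. The *ends* of a path from $u$ to $v$ are the signed vertices $u^-$ and $v^+$. We need the well-known strong form of the Gallai–Milgram theorem.

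**Lemma 5.** Let $\mathcal P$ be a partition of the vertices of a digraph $H$ into more than $\alpha(H)$ paths. Then there is a partition into $|\mathcal P|-1$ paths all of whose ends are ends of paths of $\mathcal P$.

*Proof.* Use induction on $|V(H)|$. There is an arc $xy$ between the last vertices of two paths. If $y$ is a one-vertex path, append it to $x$. Otherwise let $y'$ be its predecessor, delete $y$, and apply induction. Exactly one last vertex is lost, so $y'$ or $x$ is still a last vertex. Append $y$ to $y'$ if $y'$ is a last vertex, and otherwise to $x$. ∎

## 3. Dominating sets and ranks

**Lemma 6.** Suppose $\delta\ge1$ and $\emptyset\ne U\subseteq V$. There are a set $A\subseteq U$ with $1\le|A|\le g$ and $4a$ possibly empty *exceptional sets* such that:

1. every vertex of $U\setminus A$ with no out-neighbour in $A$ lies in an exceptional set;
2. if $v$ lies in an exceptional set $E$, then $d_D^+(v)\ge p|E|$.

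*Proof.* For $i\ge0$ let $U_i=\{v\in U:\theta^i\le d_D^+(v)<\theta^{i+1}\}$. Recursively, let $X_i$ be the set of vertices of $U_i$ with no neighbour in $I_{i-2}\cup I_{i-4}\cup\cdots$, and let $I_i$ be a maximum independent subset of $X_i$. Put $\beta_i=|I_i|$. The union of the $I_i$ over even $i$ is independent, and so is the union over odd $i$. Hence $\sum\beta_i\le2a$, and at most $2a$ of the $X_i$ are nonempty.

For each nonempty $X_i$, do the following. Put $I_i$ into $A$ and start with $Y=X_i\cap N^+(I_i)$, so that $|Y|\le a\theta^{i+1}$. By Turán's bound, some vertex of $Y$ together with its in-neighbours covers at least $|Y|/(2\beta_i)$ vertices of $Y$. Put that vertex into $A$ and remove the covered vertices from $Y$. Do this $\lceil4\beta_i\log\theta\rceil$ times, or until $Y$ is empty. The remaining set $E_i\subseteq U_i$ satisfies
$$|E_i|\le a\theta^{i+1}\theta^{-2}=\theta^i/p .$$
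Also let $E_i'=N^+(I_i)\cap\bigcup_{j\ge i+2}U_j$. Then $|E_i'|\le a\theta^{i+1}=\theta^{i+2}/p$.

Take the $E_i$ and $E_i'$ as the exceptional sets. They satisfy (2), and $|A|\le4a+8a\log\theta\le g$.

For (1), let $v\in U_j\setminus A$ have no out-neighbour in $A$. If $v\in X_j$, then $v$ has a neighbour in $I_j$. This must be an in-neighbour, so $v\in E_j$. Otherwise $v$ has a neighbour in some $I_i$ with $i\le j-2$, and likewise $v\in E_i'$. ∎

**Lemma 7.** Let $b$ be a positive integer, $t=100b$ and $F\subseteq V$. Suppose $\delta\ge40(|F|+2gt)$. There are pairwise disjoint nonempty sets $A_1,B_1,\dots,A_t,B_t\subseteq V\setminus F$, each of size at most $g$, and a *rank* $\rho(\xi)\in\{1,\dots,h+1\}$ for each signed vertex $\xi$, with the following properties. Call $\xi$ *good* if $\rho(\xi)=h+1$.

- **(R1)** If $\xi$ is not good, at most $\deg(\xi)/10$ signed vertices have rank at most $\rho(\xi)$.
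- **(R2)** If $v^+$ is good, $v$ has an out-neighbour in all but at most $2b$ of the $A_j$. If $v^-$ is good, $v$ has an in-neighbour in all but at most $2b$ of the $B_j$.

*Proof.* Choose the $A_j$ by Lemma 6 and the $B_j$ by its mirror image. Each time, let $U$ consist of all vertices outside $F$ and the sets already chosen. Regard the exceptional sets of the $A_j$ as sets of positive copies, and those of the $B_j$ as sets of negative copies. List all $8at=hb$ of them, with repetitions, as $E_1,\dots,E_{hb}$ in nondecreasing order of size.

Let $S$ consist of both copies of all vertices in $F\cup\bigcup_j(A_j\cup B_j)$. Then $|S|\le\delta/20$. Give the members of $S$ rank 1. For $\xi\notin S$, let $\rho(\xi)$ be the least $i\le h$ such that $\xi$ lies in at least $2b$ of $E_1,\dots,E_{ib}$. If there is no such $i$, let $\rho(\xi)=h+1$. Only members of $S$ have rank 1, so (R1) holds for that rank.

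Suppose $\rho(\xi)=i$ with $2\le i\le h$. Then $\xi\in E_m$ for some $m>(i-1)b$. Hence each of $E_1,\dots,E_{(i-1)b}$ has size at most $\deg(\xi)/p$. Every signed vertex outside $S$ of rank at most $i$ lies in at least $b$ of these sets. By double counting, there are at most $(i-1)\deg(\xi)/p\le\deg(\xi)/20$ such signed vertices. Adding $|S|$ gives (R1).

A good signed vertex lies outside $S$ and in fewer than $2b$ sets of the list. So (R2) follows from Lemma 6(1). ∎

We call the sets and ranks given by Lemma 7 a *system*. Applying (R1) to a non-good signed vertex of largest rank shows that at most $|V|/10$ signed vertices are not good.

**Lemma 8.** Fix a system, a vertex $x$, and a set $Y\subseteq V$ with $|Y|\le\delta/2$. Forbid a set of arcs, at most $\delta/4$ at each vertex. Then there is a path of length between 1 and $h+1$ from $x$ to a vertex $v$ with $v^+$ good, which uses no forbidden arc and has no vertex in $Y$ except possibly $x$.

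*Proof.* Take any permitted first step. If the current vertex $v$ has $v^+$ not good, move along a permitted arc to a vertex $w\notin Y\cup\{x\}$ with $\rho(w^+)>\rho(v^+)$. By (R1), at most $d^+(v)/10+\delta/2+\delta/4+1<d^+(v)$ out-neighbours are excluded, so this is possible. The rank can increase at most $h$ times. ∎

## 4. Zigzags

A *zigzag* is a sequence $w_0,u_1,w_1,\dots,u_r,w_r$ of distinct vertices, with $r\ge0$, together with arcs $u_iw_{i-1}$ and $u_iw_i$ for $1\le i\le r$. The $w_i$ are its *sinks*, and $w_0,w_r$ are its *endpoints*.

**Lemma 9.** Let $W\subseteq F\subseteq V$ with $|W|=r\ge2$, and put $q=\lfloor a/r\rfloor$. Suppose $D$ is $(|F|+8a^2+4ar)$-strong. Then some two distinct vertices of $W$ are the endpoints of a zigzag with at most $8q+3$ other vertices, all outside $F$.

*Proof.* For $w\in W$, a *$w$-chain of length $i$* is a sequence $w=v_0,v_1,\dots,v_i$ of distinct vertices with $v_1,\dots,v_i\notin F$, such that $v_jv_{j-1}$ is an arc for odd $j$ and $v_{j-1}v_j$ is an arc for even $j$. For $i\ge1$, let $\Lambda_i(w)$ be the set of vertices reached by a $w$-chain of length $i$ and by no shorter one.

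Call $z\in\Lambda_i(w)$ *flexible for $w$* if either $i$ is odd and $z$ has an in-neighbour $z'\in\Lambda_i(w)$, or $i$ is even and $z$ has an out-neighbour $z'\in\Lambda_i(w)$. The non-flexible vertices of $\Lambda_i(w)$ form an independent set, so there are at most $a$ of them.

Let $z\in\Lambda_i(w)$ be flexible. A $w$-chain of length $i$ to $z'$ avoids $z$, so it extends to $z$. Thus $z$ is reached by $w$-chains of both lengths $i$ and $i+1$, both inside $\{w\}\cup\Lambda_1(w)\cup\dots\cup\Lambda_i(w)$. If a neighbour of $z$ lies outside this set and outside $F$, one of the two chains extends to it. Therefore:

$(*)$ every neighbour of $z$ outside $F$ lies in some $\Lambda_j(w)$ with $j\le i+2$.

Let $X$ be the union of the sets of non-flexible vertices of $\Lambda_i(w)$, over all $w\in W$ and $i\le8q+3$. Then $|X|\le ra(8q+3)\le8a^2+3ar$. So the underlying graph $G$ of $D-(F\cup X)$ is connected, and every $w\in W$ has at least $r$ in-neighbours in $V(G)$. Choose distinct in-neighbours $z_w\in V(G)$, one for each $w\in W$.

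Some two of the $z_w$ are at distance at most $4q+1$ in $G$. Otherwise, for each $w$ choose vertices at distances $0,2,\dots,2q$ from $z_w$. These $r(q+1)>a$ vertices are distinct and independent, a contradiction.

So let $z_w$ and $z_{w'}$ be joined in $G$ by a path of length at most $4q+1$. We have $z_w\in\Lambda_1(w)$, and the path avoids $X$. Applying $(*)$ along it gives $z_{w'}\in\Lambda_i(w)$ for some $i\le8q+3$. As $z_{w'}\notin X$, it is flexible for $w$, so it is reached by a $w$-chain of odd length at most $8q+3$. Adding the arc $z_{w'}w'$ gives the zigzag. ∎

**Lemma 10.** Suppose $D$ is $(|F|+g^2)$-strong, $A\subseteq V\setminus F$ and $1\le|A|\le g+1$. Then $D-F$ has a zigzag on at most $5g$ vertices whose sinks include $A$.

*Proof.* Start with the vertices of $A$ as one-vertex zigzags. While there are $r\ge2$ zigzags, choose one endpoint of each. Apply Lemma 9, forbidding $F$ and all current zigzags, to merge two of them. The total number of vertices used is at most
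$$|A|+\sum_{r=2}^{|A|}\bigl(8\lfloor a/r\rfloor+3\bigr)\le4(g+1)+8a\log a\le5g .$$
Each application is valid because $5g+8a^2+4a(g+1)\le g^2$. ∎

## 5. Linkedness

Fix distinct *terminals* $x_1,y_1,\dots,x_k,y_k$. Let $\mathcal C$ be a union of vertex-disjoint cycles avoiding the terminals. A *route* for the pair $i$ is a walk from $x_i$ to $y_i$, with no terminal in its interior, in which each step traverses either an arc of $D$ forwards or an arc of $\mathcal C$ backwards.

**Lemma 11.** Let $M\ge33\ell k$. Suppose that each pair has $M$ routes of at most $\ell$ steps each. Suppose also that the $M$ routes of any one pair together visit each non-terminal at most twice, and traverse each arc of $\mathcal C$ backwards at most once. Then there are vertex-disjoint paths from $x_i$ to $y_i$ for $1\le i\le k$.

*Proof.* For each $i$, form a directed multigraph $G_i$ from $\mathcal C$ using the routes of pair $i$. Delete each arc traversed backwards, and add a *new* copy of the arc for each forward step. There are at most $M\ell$ new arcs.

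In $G_i$, out-degree minus in-degree is $M$ at $x_i$, is $-M$ at $y_i$, and is zero elsewhere. So $G_i$ contains $M$ arc-disjoint paths from $x_i$ to $y_i$. They avoid the other terminals. Every non-terminal has in-degree at most 3 in $G_i$, so it lies on at most three of them. Choose one of these paths, $P_i$, uniformly at random and independently for each $i$.

Suppose $P_i$ meets $P_j$, where $i\ne j$. Let $w$ be the first vertex of $P_i$ on $P_j$. It is not a terminal, and the arcs of the two paths entering $w$ have different tails. Only one arc of $\mathcal C$ can enter $w$, so one of these two arcs is new.

A given new arc of $G_i$ lies on $P_i$ with probability at most $1/M$. Independently, its head lies on $P_j$ with probability at most $3/M$. The same holds with $i$ and $j$ exchanged. Hence
$$\Pr(P_i\text{ meets }P_j)\le2\cdot M\ell\cdot\frac1M\cdot\frac3M=\frac{6\ell}{M}.$$
Each of these events is mutually independent of all but at most $2k-1$ others. Since $12e<33$, the Local Lemma gives a choice of pairwise disjoint paths. ∎

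The next proposition proves Theorem 3.

**Proposition 12.** If $D$ is $10^6g^2k$-strong, then $D$ is $k$-linked.

*Proof.* Let $F$ be the set of terminals. Put $\ell=32g$, $M=1100gk$, $b=22gk$ and $t=100b=2M$. Take a system from Lemma 7.

For each $j$ in turn, use Lemma 10 to find disjoint zigzags through $A_j$ and through $B_j$, and merge them by Lemma 9 with $r=2$. Always avoid the terminals, the other sets of the system, and all earlier zigzags. This gives disjoint zigzags $Z_1,\dots,Z_t$, each on at most $10g+4a+3\le11g$ vertices. Together with the terminals they use at most $25000g^2k$ vertices, so all applications are valid.

Traverse each $Z_j$ in the direction in which all of $A_j$ precedes all of $B_j$. The arcs traversed backwards, over all $j$, form a matching. By Menger's theorem, $D-F$ has disjoint paths from the set of all heads of this matching to the set of all its tails. These paths and the matching together form a union $\mathcal C$ of vertex-disjoint cycles.

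Fix $i$. By repeated use of Lemma 8 and its mirror image, find $M$ paths from $x_i$ to vertices $v_1,\dots,v_M$, and $M$ paths from vertices $u_1,\dots,u_M$ to $y_i$, such that:

- all $v_m^+$ and $u_m^-$ are good;
- each path has length between 1 and $h+1$ and contains exactly one terminal;
- no non-terminal lies on two of the paths.

This is possible because at most $2k+2M(h+1)\le\delta/2$ vertices ever need to be avoided.

By (R2), for each $m$ all but at most $4b$ indices $j$ admit both an arc from $v_m$ to $A_j$ and an arc from $B_j$ to $u_m$. As $t-4b\ge M$, we can assign distinct such indices to $m=1,\dots,M$. The $m$th route goes from $x_i$ to $v_m$, enters $A_j$, follows $Z_j$ to an in-neighbour of $u_m$ in $B_j$, and continues through $u_m$ to $y_i$.

Each route has at most $2(h+1)+2+11g\le\ell$ steps. Over these $M$ routes, a non-terminal is visited at most once on the $2M$ short paths and at most once on the zigzags. No arc is traversed backwards twice. Since this works for every $i$, Lemma 11 applies. ∎

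## 6. Linkers

An *$(A,B)$-linker* is a subdigraph $L$ containing $A\cup B$ that has a Hamilton path from $x$ to $y$ for every $x\in A$ and $y\in B$. We also require that every vertex meets at most three arcs of $L$.

**Lemma 13.** Let $A_1,B_1,\dots,A_N,B_N$ be pairwise disjoint nonempty sets of size at most $g+1$. If $D$ is $10^7g^3N$-strong, it contains vertex-disjoint $(A_j,B_j)$-linkers for $1\le j\le N$.

*Proof.* A *switch* consists of four distinct vertices, two tails and two heads, with all four arcs from the tails to the heads. Any set of $m=16a^2$ vertices contains a switch. Indeed, the average out-degree inside the set is some $d\ge8a-\frac12$. By convexity, $\sum_v\binom{d^+(v)}2\ge m\binom d2>\binom m2$, with degrees taken inside the set. So two vertices have two common out-neighbours.

For each $A_j$, choose a zigzag $w_0,u_1,\dots,u_r,w_r$ whose sinks include $A_j$. Also choose a switch, with tails named $u_{r+1},u_{r+2}$ and heads named $c,f$. Request paths, called *links*,
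$$\text{from }w_i\text{ to }u_{i+2}\quad(0\le i\le r),\qquad\text{and from }c\text{ to }u_1 .$$
For $B_j$ make the mirror-image construction, with $f'$ in the role of $f$. Request one more link, from $f$ to $f'$.

By Lemma 10, all the zigzags and switches can be chosen disjoint, on at most $11gN$ vertices in total. Each of these vertices belongs to exactly one requested pair, so there are fewer than $10gN$ pairs. Proposition 12 provides all the links, pairwise vertex-disjoint. In particular, their interiors avoid the zigzags and switches. Let $L_j$ be the union of the two zigzags, the two switches and the links for index $j$. Every vertex meets at most three of its arcs.

Consider the half of $L_j$ built for $A_j$, and any sink $w_s$. Take the links starting at $w_0,\dots,w_r$, together with the arcs
$$u_iw_{i-1}\quad(1\le i\le s),\qquad u_iw_i\quad(s<i\le r).$$
In the resulting digraph all in-degrees and out-degrees are at most 1. It has no cycle, because the next $u$-vertex after $u_i$ is $u_{i+1}$ or $u_{i+2}$. Its vertices of in-degree zero are $w_s$ and $u_1$. Its vertices of out-degree zero are $u_{r+1}$ and $u_{r+2}$. So it consists of two paths, each finishing at a tail of the switch.

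Follow the path from $w_s$, go to $c$, follow the link to $u_1$, follow the second path, and go to $f$. This is a Hamilton path of this half from $w_s$ to $f$. Symmetrically, the other half has a Hamilton path from $f'$ to any vertex of $B_j$. The link from $f$ to $f'$ joins the two. ∎

## 7. Hamilton cycles: proof of Theorems 1 and 2

Put
$$a'=4ak,\qquad b=a'h=3200a^2k,\qquad t=100b,\qquad N=kt .$$
Assume that $D$ is $10^7g^3N$-strong. This connectivity is $O(a^5\log^3(2a)\,k^2)$, as required.

### Setting up

Apply Lemma 7 $k$ times, each time taking $F$ to be the union of the sets already chosen. This gives $k$ systems whose sets are all disjoint.

For each pair $A_j,B_j$ of each system, choose two further vertices $s_j,z_j$ such that $s_j^-$ and $z_j^+$ are good in that system. Choose all these vertices distinct and outside the sets of all systems. This is possible because at least $9|V|/10$ vertices have both copies good in a given system.

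Lemma 13 gives disjoint $(A_j\cup\{s_j\},B_j\cup\{z_j\})$-linkers $L_j$ for all $N$ pairs. Fix a Hamilton path $Q_j$ of $L_j$ from $s_j$ to $z_j$. Both its ends are good.

We find the cycles one at a time, using one system for each. At each stage, obtain $D'$ from $D$ by deleting the arcs of the earlier cycles and the arcs of the linkers of later systems. It suffices to find a Hamilton cycle in $D'$.

The linkers of the current system lie in $D'$, since the earlier cycles avoided their arcs. At most $2(k-1)+3\le3k$ arcs have been deleted at each vertex. An independent set of $D'$ therefore induces a $(3k+1)$-colourable graph in $D$, so $\alpha(D')\le(3k+1)a\le a'$.

From now on, ranks and the linkers $L_1,\dots,L_t$ refer to the current system. We maintain a set $J\subseteq\{1,\dots,t\}$ and a partition $\mathcal P$ of $V\setminus\bigcup_{j\in J}V(L_j)$ into paths of $D'$. Thus
$$\mathcal P^*=\mathcal P\cup\{Q_j:j\in J\}$$
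partitions $V$ into paths. To *spend* $j\in J$ means to remove $j$ from $J$ and add $Q_j$ to $\mathcal P$. This adds only good ends to $\mathcal P$. Initially $J=\{1,\dots,t\}$, and by Lemma 5 we may take $|\mathcal P|\le a'$.

### Step 1: making all ends good

We perform rounds $i=1,\dots,h$. At the start of round $i$, we have $|\mathcal P|\le a'$ and every end in $\mathcal P$ has rank at least $i$.

Suppose an end has rank exactly $i$. By symmetry, say it is $y^+$, and put $d=d_D^+(y)$. Choose an out-neighbour $v$ of $y$ in $D'$ such that:

- $\rho(v^+)>i$;
- if $v$ has a predecessor $u$ in $\mathcal P^*$, then $\rho(u^+)>i$;
- if $v$ has a successor $w$ in $\mathcal P^*$, then $\rho(w^-)>i$.

The predecessor and successor maps are injective. So by (R1), each condition excludes at most $d/10$ vertices. Since $y$ has at least $d-3k>3d/10$ out-neighbours in $D'$, a suitable $v$ exists.

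If $v$ lies on some $Q_j$ with $j\in J$, spend $j$. Delete the arcs at $v$ from its path, and add the arc $yv$. The result is again a partition into paths, even if $v$ and $y$ were on the same path, because $v$ now has no outgoing arc.

The end $y^+$ has disappeared. Every new end is $v^+$, $u^+$, $w^-$ or an end of $Q_j$, and so has rank greater than $i$. After at most $2a'$ such operations, all ends have rank greater than $i$. Finish the round by using Lemma 5 to restore $|\mathcal P|\le a'$ without creating new ends.

After round $h$, every end is good, and at most $2a'h=2b$ indices have been spent.

### Step 2: joining the paths

Spend $a'+1$ more indices, so that $a'<|\mathcal P|\le2a'+1$. If $|\mathcal P|+|J|$ is odd, apply Lemma 5 once. Now $|\mathcal P|\le b$, $|J|\ge97b$, and $|\mathcal P|+|J|=2m$ for an integer $m$. Hence
$$m\ge48b\qquad\text{and}\qquad|J|-m=\tfrac12(|J|-|\mathcal P|)\ge48b .$$

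The $2m$ paths of $\mathcal P^*$ have $4m$ ends, all good. Say that $j\in J$ *misses* an end $v^+$ if $D'$ has no arc from $v$ to $A_j$. Say that it misses an end $v^-$ if $D'$ has no arc from $B_j$ to $v$. By (R2), each end is missed by at most $2b+3k\le3b$ indices. So there are at most $12mb$ misses in total.

Let $J_0$ consist of $m$ indices of $J$ with the fewest misses. Each has no more misses than any of the at least $48b$ indices in $J\setminus J_0$. So each $j\in J_0$ misses at most $12mb/(48b)=m/4$ ends.

Spend all indices outside $J_0$. Now $\mathcal P$ has exactly $m$ paths, which we order cyclically as $P_1,\dots,P_m$. The $i$th *gap* consists of the positive end of $P_i$ and the negative end of $P_{i+1}$. Form a bipartite graph by joining a gap to $j\in J_0$ when $j$ misses neither of its ends.

Every gap has degree at least $m-6b\ge m/2$, and every index has degree at least $3m/4$. So there is a perfect matching.

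If gap $i$ is matched to $j$, go from the last vertex of $P_i$ into $A_j$. Follow a Hamilton path of $L_j$ to a vertex of $B_j$ that sends an arc of $D'$ to the first vertex of $P_{i+1}$, and take that arc. Doing this for all gaps uses every path and every remaining linker exactly once. The result is a Hamilton cycle of $D'$. ∎

## 8. Spanning closed trails: proof of Theorem 4

Let $D$ have arc-connectivity $\lambda\ge C'a^4g^2$, where $C'$ is a sufficiently large absolute constant. Then $\delta\ge\lambda$. The implied constants below do not depend on $C'$. Call a subdigraph *balanced* if in-degree equals out-degree at every vertex. By Euler's theorem, it suffices to find a balanced, weakly connected spanning subdigraph.

**Short undirected paths.** If $R$ is a set of fewer than $\lambda/2$ arcs, the underlying graph of $D-R$ has diameter less than $4a$. Otherwise, as it is connected, it has a shortest path $v_0,\dots,v_{4a}$. For each $0\le i\le a$, choose an out-neighbour of $v_{4i}$ that meets no arc of $R$. These $a+1$ vertices are distinct and independent in $D$, a contradiction.

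**A balanced core.** Take a system from Lemma 7 with $F=\emptyset$, $b=a$ and $t=100a$. Let $W$ be the union of its sets, so $|W|=O(ag)$.

Using the diameter bound repeatedly, choose arc-disjoint undirected trails $T_1,\dots,T_t$, each with at most $8ag$ arcs, such that $T_j$ visits all of $A_j$ and afterwards all of $B_j$. Each trail arc is *forward* or *backward* according to how it is traversed. Using the bound again, choose a weakly connected subdigraph $R_0$ with $O(a^3g)$ arcs that contains all vertices of the trails but none of their arcs.

Let $K$ consist of the arcs of $R_0$ and the backward arcs. After deleting the arcs of $R_0$ and of the trails, $D$ still has arc-connectivity at least $|K|$. By the arc version of Menger's theorem, what remains has $|K|$ arc-disjoint, possibly trivial, paths from the heads of $K$ to the tails of $K$, counted with multiplicity.

Let $H_0$ be the union of $K$ and these paths. It is balanced, has maximum degree $O(a^3g)$, and contains no forward arc. Because it contains $R_0$, it stays weakly connected when any backward arcs are deleted.

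**Covering the other vertices.** By Lemma 5, partition $V\setminus V(H_0)$ into at most $a$ paths. Add these to $H_0$. Then add at most $a$ arcs between distinct weak components to obtain a weakly connected spanning subdigraph $H$. None of the added arcs is a trail arc.

Each of these at most $2a$ added paths or arcs, say from $y$ to $x\ne y$, leaves one unit of excess in-degree at $x$ and one unit of excess out-degree at $y$. We correct these pairs one at a time.

**Correcting a pair.** Call an arc *free* if it lies neither in the current $H$ nor on a trail. Each correction will add $O(ag)$ arcs, so every vertex always meets $O(a^3g)$ non-free arcs. Let $Y$ consist of $x$, $y$, $W$ and all vertices joined to $W$ by a non-free arc. Then $|Y|=O(a^4g^2)$.

By Lemma 8 and its mirror image, there are disjoint nontrivial paths of free arcs from $x$ to some $v$ and from some $u$ to $y$, with $v^+$ and $u^-$ good, that meet $Y$ only in $x$ and $y$. By (R2), since $t>4b+2a$, some index $j$ not used in an earlier correction admits arcs $vv'$ and $u'u$ with $v'\in A_j$ and $u'\in B_j$. These two arcs are free because $u,v\notin Y$.

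Add the two paths and the two arcs to $H$. Along a segment of $T_j$ from $v'$ to $u'$, add the forward arcs and delete the backward arcs. This changes out-degree minus in-degree by $+1$ at $x$, by $-1$ at $y$, and by zero elsewhere.

After all corrections, $H$ is balanced. Only backward arcs were deleted, so $H$ is still weakly connected and spanning. ∎
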